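\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{main}{Main Theorem}
\newtheorem*{uniq}{Uniqueness Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cf}{\mathcal F}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\hD}{\widehat D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\title[Unconditional uniqueness of constant mean curvature foliations]{Unconditional Uniqueness of Constant Mean Curvature Foliations on Asymptotically Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Our purpose is to prove the following theorem.

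\begin{main}
Let $(\Omega,g)$ be an asymptotically flat end of dimension $n+1$, $n\ge2$, with decay rate $q>(n-1)/2$ and nonzero mass. Then a neighborhood of infinity in $\Omega$ has a smooth foliation $\cf_o$ by constant mean curvature spheres. If $\cf$ is any foliation of an exterior domain $U\subset\Omega$ by closed hypersurfaces of constant mean curvature, then every leaf of $\cf_o$ contained in $U$ is a leaf of $\cf$. In particular, $\cf=\cf_o$ outside a compact set.
\end{main}

Nothing is assumed about the position, curvature, topology or stability of the leaves of $\cf$, and $\cf$ need not have any transverse regularity. Asymptotic flatness means that $g_{ij}-\delta_{ij}$ decays at rate $q$ with two derivatives, and that the scalar curvature $R$ is integrable and is $o(|x|^{-n-1})$. The range of $q$ is the full range in which the mass is defined. Precise definitions are given in \S1.

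Ye \cite{Y1} constructed $\cf_o$ on ends asymptotic to a Schwarzschild metric of nonzero mass. He proved that it is unique among \emph{weakly balanced} and \emph{regular} foliations, that is, assuming that the leaves do not drift too far off center and satisfy a scale invariant curvature bound. In dimension three he replaced these conditions by diameter pinching \cite{Y2}. He left open whether uniqueness holds with no condition, and expected weak balance to be necessary. The Main Theorem shows that both conditions can be dropped, in all dimensions and for a much larger class of ends.

We deduce it from a result about a single hypersurface. Here $H$, $N$ and $A_g$ denote mean curvature, outward unit normal and second fundamental form with respect to $g$.

\begin{uniq}
Let $(\Omega,g)$ be as above and $0<\delta\le1$. There is $\rho_o=\rho_o(g,\delta)$ such that a closed connected embedded hypersurface $\Sigma$ of constant mean curvature which encloses $B_{\rho_o}$ is a leaf of $\cf_o$, provided that one of the following holds:
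\begin{enumerate}
\item[1)] $\Sigma$ is a leaf of some constant mean curvature foliation of an exterior domain;
\item[2)] for all functions $f$ of mean zero on $\Sigma$,
\[
\int_\Sigma |\nabla f|_g^2-\big(|A_g|_g^2+\Ric(N,N)\big)f^2\,d\mu_g\ \ge\ -(1-\delta)\frac{H^2}{n}\int_\Sigma f^2\,d\mu_g ,
\]
which is the case if $\Sigma$ is stable;
\item[3)] $H^n|\Sigma|_g\le(2-\delta)\,n^n|S^n|$;
\item[4)] $\Sigma$ is outward minimizing.
\end{enumerate}
\end{uniq}

Most earlier work concerns stable spheres in dimension three. On asymptotically Schwarzschild ends of positive mass, Huisken and Yau \cite{HY} constructed the foliation and proved that its leaves are unique among stable spheres satisfying a pinching condition. Qing and Tian \cite{QT} removed the pinching, and Ma \cite{M1} extended their result to all metrics of decay rate $q=1$. For $q>1/2$, existence and pinched uniqueness were proved by Huang \cite{H} under parity conditions and by Nerz \cite{N} without them.

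The strongest results known to us for general asymptotics are those of Eichmair and Koerber \cite{EK}; see also the survey \cite{CM}. They construct $\cf_o$ in all dimensions, under our hypotheses together with decay of the third derivatives of $g$, and obtain local uniqueness in dimensions at most seven. In dimension three they show that stable spheres enclosing a large ball are leaves if $R\ge0$, while for $R$ of arbitrary sign they need pinching. Case 2) removes the restrictions on the dimension, the topology and the sign of $R$. In higher dimensions, global uniqueness was known in the exact Schwarzschild metric of positive mass (Brendle \cite{Br}) and for isoperimetric regions in asymptotically Schwarzschild manifolds (Eichmair and Metzger \cite{EM}). Our existence statement saves one derivative over \cite{EK}, but the main contribution is uniqueness.

The hypotheses are sharp in several respects. Euclidean space shows that the mass must be nonzero. In \S5 we show that the Main Theorem is false if $R=o(|x|^{-n-1})$ is weakened to $R=O(|x|^{-n-1})$. We also show, in every dimension and for every nonzero mass, that the constant $2$ in 3) cannot be increased. In particular, an arbitrary constant mean curvature sphere enclosing a large ball need not be a leaf. In dimension three this last fact was found by Ma \cite{M2}, whose examples have three bubbles.

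Let us describe the proof. In \S1 we construct $\cf_o$ by Ye's method of moving centers, which is also the basis of \cite{EK}. The center is located by a flux identity. The integration by parts behind it is known from \cite{H,CE,EK}, and the use of a flux to rule out drifting goes back to \cite{HY,QT}. We use an exact form which is valid on every closed hypersurface and has a quadratic remainder.

In \S2 we show that a constant mean curvature hypersurface enclosing a large ball consists, up to a small fraction of its area, of nearly round bubbles. No area or curvature bound is assumed. The tool is the Montiel--Ros proof \cite{MR} of the Heintze--Karcher inequality; Euclidean bubbling theorems based on this inequality were proved in \cite{CiM,DM,JN}. In \S3 we treat a single bubble. The difficulty is that it may come much closer to the origin than its own radius. We prove a pointwise estimate, uniform over all intermediate scales, which makes the remainder in the flux identity negligible. In \S4 we see that each of 1)--4) excludes a second bubble.

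\section{Moving Centers and a Flux Identity}

Norms, integrals, areas $|\Sigma|$, volumes $|D|$ and differential operators are Euclidean unless $g$ is indicated. We write $B_r=B_r(0)$ for open balls, $S^n=\partial B_1$, and $\omega_n$ for the volume of the unit $n$-ball.

\begin{defn}
An \emph{asymptotically flat end} with decay rate $q>(n-1)/2$ is $\Omega=\R^{n+1}\setminus B_{R_o}$ with a smooth metric $g_{ij}=\delta_{ij}+h_{ij}$ such that
\[
|h|+|x||\partial h|+|x|^2|\partial^2h|\le C|x|^{-q},\qquad R\in L^1(\Omega),\qquad R=o(|x|^{-n-1}).
\]
Its \emph{mass} is
\[
m=\frac1{2n|S^n|}\lim_{r\to\infty}\int_{\partial B_r}(\dv h-d\tr h)(x/r).
\]
\end{defn}

The ends of \cite{Y1} are of this type, with $q=n-1$. We rescale so that $R_o=1$, and decrease $q$ so that
\begin{equation}\label{q}
(n-1)/2<q<n/2 .
\end{equation}
Then $q$ is not an integer, $q<n-1$, and $1+2q>n$.

\begin{defn}
A \emph{closed hypersurface} $\Sigma\subset\Omega$ is always compact, connected, embedded and without boundary. It \emph{encloses} the subsets of the bounded component $D=D(\Sigma)$ of $\R^{n+1}\setminus\Sigma$. If $\Sigma$ encloses $B_1$, it is \emph{outward minimizing} if $|\Sigma|_g\le|\partial E|_g$ for all bounded open $E\supset D$.
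\end{defn}

\begin{defn}
An \emph{exterior domain} is a set $U=\R^{n+1}\setminus K$, where $K\supset\overline B_1$ is compact and connected. A \emph{constant mean curvature foliation} of $U$ is a partition of $U$ into closed $C^2$ (hence smooth) hypersurfaces, each of constant mean curvature in $g$.
\end{defn}

Let $\nu$, $A=d\nu$ and $\bar H=\tr A$ be the Euclidean outward normal, second fundamental form and mean curvature of a closed hypersurface $\Sigma$. Extend $A$ by zero in the normal direction and regard $\nu$ as a covector. Then
\begin{equation}\label{H}
H=\alpha^{ij}\,(A_{ij}-\Gamma_{ij}^k\nu_k),\qquad \alpha^{ij}=\frac{g^{ij}-N^iN^j}{|\nu|_g},\qquad N^i=\frac{g^{ij}\nu_j}{|\nu|_g}.
\end{equation}
Expanding in $h$, with $e_1,\dots,e_n$ an orthonormal tangent frame, we get $H=\bar H+\ell+Q$, where
\[
\ell=\tfrac12h(\nu,\nu)\bar H-\la h,A\ra-\sum_k(\partial_{e_k}h)(e_k,\nu)+\tfrac12\sum_k(\partial_\nu h)(e_k,e_k),
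\]
and $Q$ is a sum of contractions $h*h*A$ and $h*\partial h$ with coefficients smooth in $(h,\nu)$.

For an affine function $V$ put
\[
\mathbb U_V=V(\dv h-d\tr h)-h(\nabla V,\cdot)+(\tr h)\,dV .
\]
Then $\dv\mathbb U_V=V\mathcal R$, where $\mathcal R=\dv\dv h-\Delta\tr h=R+O(|x|^{-2-2q})$. Note that $\mathcal R$ is integrable and is $o(|x|^{-n-1})$. Define a number $M$ and a vector $P$ by
\[
M(\Sigma)=\int_\Sigma\mathbb U_1(\nu),\qquad P^k(\Sigma)=\int_\Sigma\mathbb U_{x^k}(\nu).
\]
If $B_\rho\subset D\subset B_{3\lambda}$ and $\rho\to\infty$, the divergence theorem and dominated convergence give
\begin{equation}\label{MP}
M(\Sigma)=2n|S^n|m+o(1),\qquad P(\Sigma)=o(\lambda).
\end{equation}

Given $\lambda>0$ and $a\in\R^{n+1}$, we measure the deviation of $\Sigma$ from $\partial B_\lambda(a)$ by
\begin{equation}\label{WB}
W=\nu-\frac{x-a}\lambda,\qquad B=dW=A-\frac1\lambda I .
\end{equation}

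\begin{lem}\label{flux}
For every closed hypersurface $\Sigma$ and all $\lambda$, $a$,
\begin{equation}\label{F}
2\int_\Sigma\Big(H-\frac n\lambda\Big)(x-a)=M(\Sigma)\,a-P(\Sigma)+\mathcal E,
\end{equation}
where
\[
\mathcal E=\int_\Sigma(\tr_\Sigma h-2\lambda\tr B)\,W+(2Q-\la h,B\ra)(x-a).
\]
\end{lem}

\begin{proof}
Let $Y$ be the tangential part of $h(\nu,\cdot)$. Since
\[
\dv_\Sigma Y=\sum_k(\partial_{e_k}h)(e_k,\nu)+\la h,A\ra-\bar Hh(\nu,\nu),
\]
we have $2\ell=-(\dv h-d\tr h)(\nu)-\dv_\Sigma Y-\la h,A\ra$. Fix a vector $e$ and let $V=\la x-a,e\ra$, so that $\la\nu,e\ra=V/\lambda+\la W,e\ra$. Observe that
\[
\mathbb U_V(\nu)=V(\dv h-d\tr h)(\nu)-h(e^\top,\nu)+\la\nu,e\ra\tr_\Sigma h .
\]
Integration by parts now gives
\[
2\int_\Sigma V\ell+\int_\Sigma\mathbb U_V(\nu)=\int_\Sigma\la\nu,e\ra\tr_\Sigma h-V\la h,A\ra=\int_\Sigma\la W,e\ra\tr_\Sigma h-V\la h,B\ra .
\]
Moreover $\bar H-n/\lambda=\tr B$, and $\int_\Sigma\nu=\int_\Sigma\bar H\nu=0$. Hence $\int_\Sigma V\tr B=-\lambda\int_\Sigma\la W,e\ra\tr B$. These two formulas and $H-n/\lambda=\tr B+\ell+Q$ yield \eqref{F}.
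\end{proof}

Fix $p>n$. Let $\mathcal X$ be the space of functions in $W^{2,p}(S^n)$ which are $L^2$-orthogonal to the coordinate functions. For $|a|\le\lambda/2$ and small $\varphi\in\mathcal X$, let $\Sigma(\lambda,a,\varphi)$ be the image of
\[
X(\theta)=a+\lambda(1+\varphi(\theta))\theta,\qquad\theta\in S^n .
\]

\begin{prop}\label{exist}
Let $m\ne0$. There are $\varepsilon_o,\lambda_o>0$ such that for each $\lambda>\lambda_o$ there is exactly one pair $(a,\varphi)$ with $|a|\le\lambda/2$ and $\|\varphi\|_{\mathcal X}\le\varepsilon_o$ for which $\Sigma(\lambda,a,\varphi)$ has $H\equiv n/\lambda$. The resulting spheres $\Sigma_\lambda$ form a smooth foliation of a neighborhood of infinity.
\end{prop}

\begin{proof}
We first solve
\begin{equation}\label{LS}
\lambda H-n=\la b,\theta\ra\quad\text{in }L^p(S^n)
\end{equation}
for $(\varphi,b)\in\mathcal X\times\R^{n+1}$. When $h=0$, the linearization at $(0,0)$ is the isomorphism $(\varphi,b)\mapsto-(\Delta+n)\varphi-\la b,\theta\ra$. Let $\mathcal D$ stand for any of $\lambda\partial_\lambda$, $\lambda\partial_{a^k}$. By \eqref{H}, the term $\lambda(H-\bar H)$, its differential in $\varphi$, and its $\mathcal D$-derivatives are $O(\lambda^{-q})$. This uses two derivatives of $h$. For large $\lambda$ the implicit function theorem gives a solution, unique in a fixed neighborhood of $(0,0)$, with
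\begin{equation}\label{est}
\|\varphi\|_{\mathcal X}+\|\mathcal D\varphi\|_{\mathcal X}+|b|+|\mathcal Db|\le C\lambda^{-q}.
\end{equation}
By elliptic regularity it is smooth in $(\lambda,a,\theta)$.

Apply Lemma \ref{flux} to this solution. The left side of \eqref{F} equals
\[
\Phi(\lambda,a):=\frac{2|S^n|}{n+1}\lambda^nb
\]
up to $\lambda^n$ times an integral over $S^n$ of products of $b$ with $\varphi$ or $\nabla\varphi$. Likewise, $\mathcal E$ is $\lambda^n$ times an integral of terms, each containing at least two factors from the list
\[
\varphi,\quad\nabla\varphi,\quad\nabla^2\varphi,\quad h\circ X,\quad\lambda(\partial h)\circ X .
\]
The factor $\nabla^2\varphi$ occurs at most once in each term, and all coefficients are smooth in $(\theta,\varphi,\nabla\varphi,h\circ X)$. By \eqref{est} and $\mathcal DX=O(\lambda)$ we obtain
\[
\Phi=Ma-P+\mathcal E',\qquad|\mathcal E'|+|\mathcal D\mathcal E'|\le C\lambda^{n-2q}=o(\lambda).
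\]
By the divergence theorem,
\[
\mathcal DM=\int_\Sigma\mathcal R\,\la\mathcal DX,\nu\ra=o(1),\qquad\mathcal DP=\int_\Sigma\mathcal R\,\la\mathcal DX,\nu\ra\,x=o(\lambda).
\]
Put $\bar m=2n|S^n|m$. Using \eqref{MP} we find, uniformly in $|a|\le\lambda/2$,
\[
\Phi=\bar ma+o(\lambda),\qquad\partial_a\Phi=\bar mI+o(1),\qquad\partial_\lambda\Phi=o(1).
\]
Thus $a\mapsto a-\Phi/\bar m$ is a contraction of $\overline B_{\lambda/2}$, and $b$ vanishes at exactly one point $a(\lambda)$. This point depends smoothly on $\lambda$, with $a(\lambda)=o(\lambda)$ and $a'(\lambda)=o(1)$. Along the resulting family, $dX/d\lambda=\theta+o(1)$ by \eqref{est}. So the spheres move outward with positive normal speed and tend to infinity. Hence they form a smooth foliation.
\end{proof}

\section{Bubbling}

Let $\Sigma$ be a closed hypersurface of constant mean curvature which encloses $B_1$, and suppose that $\rho=\min_\Sigma|x|$ is large. Comparison with coordinate spheres at the farthest and nearest points gives
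\begin{equation}\label{pos}
0<H\le2n/\rho .
\end{equation}
We put $\lambda=n/H\ge\rho/2$, $\hS=\lambda^{-1}\Sigma$ and $\hD=\lambda^{-1}D$. Then $\hS$ has mean curvature $n$ in the metric $\hat g_{ij}(y)=g_{ij}(\lambda y)$. As $\rho\to\infty$, this metric tends to the Euclidean metric uniformly on the complement of $\hD$, and in $C^2$ outside any neighborhood of the origin.

\begin{lem}\label{mono}
There are $C,t_o>0$ such that for large $\rho$ and $0<s\le t\le t_o\lambda$,
\[
s^{-n}|\Sigma\cap B_s|\le(1+C\rho^{-q}+Ct/\lambda)\,t^{-n}|\Sigma\cap B_t| .
\]
Consequently, for all $s>0$ and $\beta>n$,
\begin{equation}\label{area}
|\Sigma\cap B_s|\le C|\hS|s^n,\qquad\int_\Sigma|x|^{-\beta}\le C_\beta|\hS|\rho^{n-\beta}.
\end{equation}
\end{lem}

\begin{proof}
Let $v(s)=|\Sigma\cap B_s|_g$ and $\Theta=\sup_{s\le t}s^{-n}v(s)$. The tangential $g$-divergence of the position field is $n+O(|x|^{-q})$. The first variation and coarea formulas give, for almost every $s\in(\rho,t)$,
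\[
nv(s)\le s(1+Cs^{-q})v'(s)+\frac{Cs}\lambda v(s)+C\int_{\Sigma\cap B_s}|x|^{-q}.
\]
The last integral is at most $C\Theta s^{n-q}$. Hence $(s^{-n}v)'\ge-C\Theta(s^{-1-q}+\lambda^{-1})$. Since $v$ is nondecreasing and vanishes for $s\le\rho$, integration yields $\Theta\le t^{-n}v(t)+C\Theta(\rho^{-q}+t/\lambda)$. This proves the first assertion. For \eqref{area}, take $t=t_o\lambda$ and sum over dyadic annuli.
\end{proof}

The next lemma is standard. Part (b) is the smooth case of Allard's theorem, and we recall the blow-up argument (cf.\ \cite{W}) to make clear that $C^2$ control of the metrics suffices.

\begin{lem}\label{allard}
Let $g_i$ tend to the Euclidean metric in $C^2_{loc}(O)$, where $O\subset\R^{n+1}$ is open. Let $S_i$ be properly embedded hypersurfaces of $O$ whose mean curvatures in $g_i$ are constant and uniformly bounded.
\begin{enumerate}
\item[(a)] For $y\in S_i$ in a fixed compact subset of $O$ and small $t$, we have $|S_i\cap B_t(y)|\ge(1-Ct-o(1))\,\omega_nt^n$.
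\item[(b)] If the area measures of $S_i$ converge to that of a smooth properly embedded hypersurface $S$, then $S_i\to S$ locally as single graphs in $C^{2,1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Repeat the preceding computation with center $y$, in linear coordinates in which $g_i(y)$ is Euclidean. All relative errors are then $O(s)$. So the area ratio at radius $s\le t$ is at most $1+Ct+o(1)$ times the area ratio at radius $t$. Letting $s\to0$ gives (a).

In (b), it follows that area ratios at radii tending to zero are at most $1+o(1)$. If the curvatures were not locally bounded, point selection, rescaling and Schauder estimates would produce a complete nonflat minimal hypersurface with area ratios at most $1$. This contradicts the equality case of the monotonicity formula. Thus $S_i$ is locally a union of graphs, bounded in $C^{2,3/4}$ by the Schauder estimates. Convergence of the measures leaves exactly one graph.
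\end{proof}

Now let $\Sigma_i$ be a sequence of hypersurfaces as above, with $\rho_i\to\infty$. We often omit the index $i$. When we translate $\hS_i$, we pass to a subsequence so that the translated origins converge to a point $o\in\R^{n+1}\cup\{\infty\}$. The metrics then converge in $C^2_{loc}$ away from $o$.

\begin{prop}\label{bubble}
After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(I)] $|\hS_i|\to|S^n|$, and for suitable points $z_i$ the area measures of $\hS_i-z_i$ converge to that of $S^n$.
\item[(II)] $\liminf|\hS_i|\ge2|S^n|$, and there are points $z_i^1,z_i^2$ with $\liminf|z_i^1-z_i^2|\ge2$ such that the following holds for $l=1,2$. In $B_3$, the area measures of $\hS_i-z_i^l$ converge to that of a finite union of unit spheres, one of which is $S^n$. These spheres bound disjoint open balls, and each compact subset of these balls lies in $\hD_i-z_i^l$ for large $i$.
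\end{enumerate}
\end{prop}

\begin{proof}
For $y\in\hS$ let $c(y)$ be the largest $t$ such that $B_t(y-t\nu(y))\subset\hD$. Put $z(y)=y-c(y)\nu(y)$.

\smallskip
\emph{Step 1. The mean value of $|c-1|$ on $\hS$ tends to zero.}
The first variation formula for the position field, and the divergence theorem on $D\setminus B_\rho$, give
\begin{equation}\label{mink}
|\hS|=(n+1+o(1))\,|\hD| .
\end{equation}

Next, $c\le4$ for large $i$. Otherwise $\overline B_4(t_1e)\subset\hD$ for some unit vector $e$ and some $t_1\ge0$. Move the ball $B_2(te)$ outward, starting from $t=t_1+2$, until it first touches $\hS$. The contact point lies on the forward hemisphere, hence outside $B_2$. There the ball has mean curvature $n/2+o(1)<n$ in $\hat g$, which is impossible for an interior contact.

For $0<t<c(y)$ the form $I-tA$ on $T_y\hS$ is nonnegative. In \eqref{H} we have $\alpha=I+O(\rho^{-q})$ on $T_y\hS$. Therefore
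\[
(1-C\rho^{-q})\tr(I-tA)\le\la\alpha,I-tA\ra\le n(1-t)+C\rho^{-q}+C|\partial\hat g| .
\]
Thus $0\le\frac1n\tr(I-tA)\le1-t+\gamma$, where $\gamma=C(\rho^{-q}+|\partial\hat g|)$. In particular $c\le1+\gamma$. By scale invariance and \eqref{area},
\[
\int_{\hS}|\partial\hat g|^n=\int_\Sigma|\partial h|^n\le C|\hS|\rho^{-nq}.
\]
So the mean values of $\gamma^n$ and $\gamma$ tend to zero. Every point of $\hD$ has the form $y-t\nu(y)$ with $0<t\le c(y)$. The area formula and the arithmetic-geometric mean inequality give
\[
|\hD|\le\int_{\hS}\int_0^{c}\det(I-tA)\,dt\le\int_{\hS}\Big(\frac{1-(1-c)_+^{n+1}}{n+1}+C(\gamma+\gamma^n)\Big).
\]
By \eqref{mink}, the mean value of $(1-c)_+^{n+1}$ tends to zero. As $c\le1+\gamma$, Step 1 follows.

\smallskip
\emph{Step 2. Let $y_i,y_i'\in\hS_i$, with $c(y_i),c(y_i')\to1$ and $\inf|y_i|>0$. Then $|z(y_i)-z(y_i')|$ has no limit point in $(0,2)$.}
Suppose otherwise, and translate $z(y_i)$ to $0$. Along a subsequence, the complements of $\hD_i$ converge locally in the Hausdorff sense to a closed set $Z$ disjoint from $B_1$. It contains the point $\lim y_i\in S^n\setminus\{o\}$. It misses a nonempty open subset of $S^n$, namely the part inside the limit of the balls at $y_i'$.

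Since $S^n\setminus\{o\}$ is connected, there is an open geodesic disc in $S^n\setminus Z$ whose closure meets $Z$ in exactly one point $y_*$, with $y_*\ne o$. Let $d$ be the spherical distance from the center of the disc, and put $\psi=e^{-\kappa d^2}-e^{-\kappa d(y_*)^2}$ with $\kappa$ large. On a small closed neighborhood $\mathcal N\subset S^n$ of $y_*$ we have $\Delta\psi>0$. Also $\psi<0$ on $Z\cap\mathcal N\setminus\{y_*\}$. Consider
\[
f(y)=|y|-t\psi(y/|y|)\quad\text{on}\quad T=\{y:\ y/|y|\in\mathcal N,\ \big||y|-1\big|\le\eta\},
\]
where $\mathcal N$ and $\eta$ are so small that $o\notin T$. For small fixed $t>0$ we have $f>1$ on $Z\cap\partial T$, while $f(y_*)=1$.

Hence for large $i$ the minimum of $f$ on $T\setminus\hD_i$ is attained at a point $y\in\hS_i$ interior to $T$, and $1-o(1)\le|y|\le1+Ct$. A sublevel set of $f$ touches $\hS_i$ from inside at $y$. Its mean curvature there in $\hat g_i$ is
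\[
n/|y|-t\Delta\psi+O(t^2)+o(1)<n,
\]
a contradiction.

\smallskip
\emph{Step 3. Counting.}
By Step 1 there are $\eta_i\to0$ such that $|c-1|\le\eta_i$ outside a set of area $o(|\hS|)$. Let
\[
G=\{y\in\hS:\ |c(y)-1|\le\eta_i,\ |y|\ge s_i\}.
\]
By Step 2, if $s_i\to0$ slowly enough, then $|z(y)-z(y')|\notin[s_i,2-s_i]$ for all $y,y'\in G$. By \eqref{area}, $|\hS\setminus G|=o(|\hS|)$.

The relation $|z(y)-z(y')|<s_i$ is an equivalence relation on $G$. Let $G_1,\dots,G_k$ be its classes, where $k=k_i$ may be unbounded, and choose $\zeta_j\in z(G_j)$. For $y\in G_j$ the half-open segment $[\zeta_j,y)$ lies in $B_{c(y)}(z(y))\subset\hD$. So the radial projection $\pi_j:G_j\to\partial B_1(\zeta_j)$ is injective. Since $\nu(y)=y-\zeta_j+o(1)$, it moves points by $o(1)$ and has Jacobian $1+o(1)$. Furthermore, $\hD$ contains disjoint balls of radius $1-o(1)$ about the points $\zeta_j$. All of this is uniform in $j$. With \eqref{mink} we obtain
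\[
(1-o(1))|\hS|\le\sum_j|\pi_j(G_j)|\le k|S^n|\le(n+1+o(1))|\hD|=(1+o(1))|\hS| .
\]
Therefore
\begin{equation}\label{defect}
|\hS|=(1+o(1))k|S^n|,\qquad|\hS\setminus G|+\sum_j|\partial B_1(\zeta_j)\setminus\pi_j(G_j)|=o(k).
\end{equation}

If $k=1$ along a subsequence, we have (I). Otherwise put
\[
d_j=|B_5(\zeta_j)\cap\hS\setminus G|+\sum_{l:\,|\zeta_l-\zeta_j|<5}|\partial B_1(\zeta_l)\setminus\pi_l(G_l)| .
\]
The balls $B_5(\zeta_j)$ have bounded overlap, so $\sum d_j=o(k)$ by \eqref{defect}. Since $k\ge2$, the two smallest $d_j$ tend to zero. Let $z_i^1,z_i^2$ be the corresponding centers. Passing to a subsequence along which the relative positions of the neighboring centers converge, we get (II).
\end{proof}

\section{A Single Bubble}

This section is devoted to the proof of the following.

\begin{prop}\label{one}
If $m\ne0$ and \textup{(I)} holds, then $\Sigma_i=\Sigma_{\lambda_i}$ along a subsequence.
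\end{prop}

By Lemma \ref{allard}(a), $\hS_i$ lies within distance $o(1)$ of $\partial B_1(z_i)\cup\{0\}$. Since it is connected and encloses the origin, $|z_i|\le1+o(1)$. We may assume that $z_i\to z$ with $|z|\le1$, and that $\Sigma_i\subset B_{3\lambda_i}$. The delicate case is $|z|=1$, since we have no information on the ratio $\lambda_i/\rho_i$.

\begin{lem}\label{limits}
Let $x_i\in\Sigma_i$ and $r_i=|x_i|$. A subsequence of $r_i^{-1}\Sigma_i$ converges in $C^{2,1/2}_{loc}(\R^{n+1}\setminus\{0\})$, with multiplicity one, to a hyperplane or a round sphere. In particular, $|A|\le C/|x|$ on $\Sigma_i$, with $C$ independent of $i$.
\end{lem}

\begin{proof}
If $r_i/\lambda_i$ does not tend to zero, apply Lemma \ref{allard}(b) to $\hS_i$. Suppose $r_i/\lambda_i\to0$. Apply Lemma \ref{mono} with outer radius $t\lambda_i$, and let first $i\to\infty$ and then $t\to0$. For each $s>0$ this gives
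\[
\limsup_{i\to\infty}\frac{|\Sigma_i\cap B_{sr_i}|}{(sr_i)^n}\le\lim_{t\to0}\frac{|\partial B_1(z)\cap B_t|}{t^n}\le\omega_n .
\]
Hence a subsequence of $r_i^{-1}\Sigma_i$ converges to a varifold with mass at most $\omega_ns^n$ in each $B_s$. It is stationary away from the origin, and a cutoff argument shows that it is stationary in $\R^{n+1}$, since $n\ge2$. By Lemma \ref{allard}(a) it is nonzero and has density at least $1$ on its support away from the origin. Its density at infinity is at most $1$. By the equality case of the monotonicity formula \cite{S}, it is a hyperplane of multiplicity one. Now apply Lemma \ref{allard}(b). The curvature bound follows by choosing $x_i$ to maximize $|x||A|$.
\end{proof}

Let $x_i^*$ be a point of $\Sigma_i$ farthest from the origin, and put $a_i=x_i^*-\lambda_i\nu(x_i^*)$. Then $a_i/\lambda_i\to z$. Define $W$ and $B$ by \eqref{WB} with $\lambda=\lambda_i$ and $a=a_i$, so that $W(x_i^*)=0$.

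\begin{lem}\label{key}
There is a constant $C$ independent of $i$ such that on $\Sigma_i$
\[
|B|\le C|x|^{-1-q},\qquad|W|\le C|x|^{-q}.
\]
\end{lem}

\begin{proof}
We have $\tr B=\bar H-H$, and $H$ is constant. Formula \eqref{H}, its tangential derivative, and $|A|\le C/|x|$ give
\begin{equation}\label{tr}
|\tr B|\le C|x|^{-1-q},\qquad|\nabla\bar H|\le C|x|^{-q}|\nabla A|+C|x|^{-2-q}.
\end{equation}
Also $|\nabla A|=|\nabla B|\le|\nabla^2W|$. From $\Delta\nu=\nabla\bar H-|A|^2\nu$ and $\Delta x=-\bar H\nu$ we deduce
\begin{equation}\label{ell}
\big|\Delta W+\la A,dW\ra\nu\big|\le C|x|^{-q}|\nabla^2W|+C|x|^{-2-q}.
\end{equation}

Suppose that $\Lambda_i=\max_{\Sigma_i}|x|^{1+q}|B|\to\infty$ along a subsequence. Let the maximum be attained at $x_i$, put $r_i=|x_i|$, and let $S$ be the limit given by Lemma \ref{limits}. On $r_i^{-1}\Sigma_i$ define
\[
w_i(y)=\Lambda_i^{-1}r_i^q\big(W(r_iy)-W(x_i)\big).
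\]
Then $|dw_i|\le|y|^{-1-q}$, with equality at the unit vector $x_i/r_i$. Since $S\setminus\{0\}$ is connected, the $w_i$ are locally bounded. By \eqref{ell},
\[
\big|\Delta w_i+\la A,dw_i\ra\nu\big|\le Cr_i^{-q}|y|^{-q}|\nabla^2w_i|+C\Lambda_i^{-1}|y|^{-2-q}.
\]
As $r_i\to\infty$, the first term on the right can be absorbed in the interior $L^p$ estimates. So the $w_i$ are locally bounded in $W^{2,p}$ for $p>n$. A subsequence converges in $C^1_{loc}$ to a map $w:S\setminus\{0\}\to\R^{n+1}$ which satisfies $\Delta w+\la A,dw\ra\nu=0$ and is therefore smooth. Its differential is a symmetric endomorphism of $TS$, is trace free by \eqref{tr}, and satisfies
\[
|dw|\le|y|^{-1-q},\qquad dw\not\equiv0 .
\]
We show that no such $w$ exists.

Let $S$ be a hyperplane. Then the components of $dw$ are harmonic. If $0\notin S$, they vanish by the maximum principle. If $0\in S$, expand them in spherical harmonics about $0$. Each coefficient is a linear combination of two integer powers of $|y|$, or of $1$ and $\log|y|$. It is bounded by $C|y|^{-1-q}$ for all $|y|\in(0,\infty)$. Since $q$ is not an integer, it vanishes.

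Let $S$ be a sphere, which we rescale to radius one. Put $u=\la w,\nu\ra$. Because $dw$ takes tangential values,
\[
\nabla u=w^\top,\qquad\nabla^2u+uI=dw,\qquad\Delta u+nu=0\quad\text{on }S\setminus\{0\}.
\]
If $0\in S$, integrating the bound for $dw$ gives $|u|+|\nabla u|\le C|y|^{-q}$. In Green's formula outside a disc of radius $s$ about $0$, the boundary terms are then $O(s^{n-1-q})$, which tends to zero by \eqref{q}. So in either case $\Delta u+nu=0$ on all of $S$ in the sense of distributions. Hence $u$ is a first spherical harmonic and $dw=0$. This contradiction proves the bound for $B$.

To bound $W$, we claim that each $x\in\Sigma_i$ can be joined, by a curve of length at most $C|x|$ in $\Sigma_i\setminus B_{|x|/2}$, either to $x_i^*$ or to a point $x'$ with $|x'|\ge2|x|$. If no uniform $C$ existed, we could apply Lemma \ref{limits} to a sequence of offending points. In a limit hyperplane, there is a ray from the limit point along which $|y|$ increases. In a limit sphere, the set $\{|y|\ge1\}$ is path connected and contains the limits of $x_i/r_i$ and $x_i^*/r_i$. In both cases the curve lifts to $\Sigma_i$ for large $i$, which proves the claim.

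Along such a curve $W$ changes by at most $C|x|^{-q}$. Iterating until $x_i^*$ is reached and summing a geometric series, we get $|W(x)|\le C|x|^{-q}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
The left side of \eqref{F} vanishes on $\Sigma_i$. By Lemmas \ref{limits} and \ref{key} and $|x|\le3\lambda_i$, the integrand of $\mathcal E$ is at most $C\lambda_i|x|^{-1-2q}$. By \eqref{area},
\[
|\mathcal E|\le C\lambda_i\rho_i^{\,n-1-2q}=o(\lambda_i).
\]
Dividing \eqref{F} by $\lambda_i$ and using \eqref{MP}, we obtain $mz=0$. Hence $z=0$.

Being connected, $\hS_i$ now stays away from the origin, and it converges to $S^n$ in $C^{2,1/2}$. For $\xi$ near $0$, write $\hS_i$ as the radial graph of $1+\varphi_{i,\xi}$ about $\xi$. The maps $\xi\mapsto\int_{S^n}\varphi_{i,\xi}\,\theta$ converge in $C^1$ to the corresponding map for $S^n$, which vanishes at $0$ and has differential $-\frac{|S^n|}{n+1}I$ there. So they have zeros $\xi_i\to0$. Thus $\Sigma_i=\Sigma(\lambda_i,\lambda_i\xi_i,\varphi_{i,\xi_i})$ with $\varphi_{i,\xi_i}\to0$ in $\mathcal X$. Proposition \ref{exist} gives $\Sigma_i=\Sigma_{\lambda_i}$ for large $i$.
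\end{proof}

\section{Uniqueness}

We need only the following properties of a foliation.

\begin{lem}\label{order}
Let $\cf$ be a partition of an exterior domain $U=\R^{n+1}\setminus K$ into closed hypersurfaces. Then the leaves enclose $K$ and are nested. If a compact set $T$ meets $U$, there is an outermost leaf $\Sigma'$ meeting $T$, and $T\subset\overline{D(\Sigma')}$.
\end{lem}

\begin{proof}
If a leaf does not enclose the connected set $K$, its closed inside lies in $U$ and is a union of leaves. Take a maximal chain among the closed insides of these leaves. Its intersection contains a point, and the closed inside of the leaf through that point lies in every member of the chain. A leaf strictly inside this one contradicts maximality. So all leaves enclose $K$. Being disjoint and connected, they are nested.

If no leaf meeting $T$ were outermost, the open insides of these leaves would cover $T$. One of them would then contain $T$, although its boundary meets $T$. The last assertion follows from nestedness.
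\end{proof}

\begin{proof}[Proof of the Uniqueness Theorem]
We show that $\Sigma$ is one of the spheres $\Sigma_\lambda$ if $\rho_o$ is large. Otherwise there are counterexamples $\Sigma_i$ with $\rho_i\to\infty$, all satisfying the same one of the conditions 1)--4). By Propositions \ref{bubble} and \ref{one} we may assume (II). This contradicts 3) at once.

\smallskip
Suppose that 2) holds. Consider the limit about $z_i^l$. Remove from $S^n$ the point $o$, if it lies there, and the finitely many points of tangency with other limit spheres. Points have zero capacity for $n\ge2$. So there is a smooth $f^l$ with compact support in the remaining set such that
\[
\int_{S^n}|\nabla f^l|^2<\frac{\delta n}2\int_{S^n}(f^l)^2 .
\]
Extend $f^l$ to be constant along rays near $S^n$, and cut it off in a thin shell, so that its support avoids $o$ and the other limit spheres. Translating by $z_i^l$ gives functions $f_i^l$ on $\hS_i$. We may assume that $z_i^1-z_i^2$ converges or tends to infinity. If the shells are thin enough, then $f_i^1$ and $f_i^2$ have disjoint supports for large $i$.

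On these supports the Ricci curvature of $\hat g_i$ tends to zero, and $|A_{\hat g_i}|^2\ge n$ because the mean curvature is $n$. Bound the tangential gradient by the ambient gradient and use the convergence of the area measures. For large $i$ we find that the quadratic form in 2), evaluated at $f_i^l$, is at most $-(1-\delta/2)n\int(f_i^l)^2d\mu_{\hat g_i}$. The same inequality holds for all linear combinations of $f_i^1$ and $f_i^2$. A nonzero combination of mean zero violates 2).

\smallskip
For 1) and 4), consider the limit about $z_i^1$. We first observe that $S^n$ is tangent to another limit sphere. If not, then for some small $s>0$ the sphere $\partial B_{1+s}$ avoids $o$ and all limit spheres. By Lemma \ref{allard}(a) it also avoids $\hS_i-z_i^1$ for large $i$. But this connected hypersurface has points inside $\partial B_{1+s}$, and the bubble about $z_i^2$ provides points outside.

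After a rigid motion, then, two of the limit balls are the unit balls centered at $(0,\pm1)$ in coordinates $(w,t)\in\R^n\times\R$.

Suppose that 4) holds. Comparing $\hD_i$ with $\hD_i\cup B_r$ gives
\[
|\hS_i\cap B_r|\le(1+o(1))\,|\partial B_r\setminus\hD_i| .
\]
Letting $i\to\infty$, we obtain $(2-Cr)\omega_nr^n\le Cr^{n+1}$, which is false for small $r$.

Finally suppose that 1) holds. Consider the solid neck
\[
T=\{(w,t):\ |t|\le3r^2,\ |w|\le\phi(t)\},\qquad\phi(t)=r+nt^2/r .
\]
For small $r$ its two flat faces lie in the two open balls, because $(r+9nr^3)^2+(1-3r^2)^2<1$. Its lateral boundary avoids $o$. Since $\phi'=O(r)$, the outward mean curvature of the lateral boundary is
\[
\frac{n-1}{\phi\,(1+\phi'^2)^{1/2}}-\frac{\phi''}{(1+\phi'^2)^{3/2}}=-\frac{n+1}r+O(r)<0 .
\]
Fix such an $r$. For large $i$ the flat faces lie in $\hD_i$, the lateral boundary has negative mean curvature in $\hat g_i$, and $\hS_i$ meets $T$. Let $\Sigma'$ be the outermost leaf meeting $T$ of the rescaled foliation to which $\hS_i$ belongs. Then $\hD_i\subset D(\Sigma')$, so $\Sigma'$ avoids the flat faces. Thus $T$ touches $\Sigma'$ from inside at a point of its lateral boundary, and $\Sigma'$ has negative mean curvature. This contradicts \eqref{pos}.
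\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take $\rho_o$ as just obtained for $\delta=1$. Choose $\lambda_1>\lambda_o$ such that $\Sigma_{\lambda_1}$ encloses $B_{\rho_o}$, and set $\cf_o=\{\Sigma_\lambda:\lambda>\lambda_1\}$. (After enlarging $\rho_o(g,\delta)$, the Uniqueness Theorem holds as stated with this $\cf_o$.)

Let $\Sigma_\lambda\in\cf_o$ be contained in $U$, and let $\Sigma'$ be the outermost leaf of $\cf$ which meets it. By Lemma \ref{order}, $D(\Sigma_\lambda)\subset D(\Sigma')$, so $\Sigma'$ encloses $B_{\rho_o}$. By case 1), $\Sigma'=\Sigma_{\lambda'}$ for some $\lambda'$. Since it meets $\Sigma_\lambda$, we have $\lambda'=\lambda$.
\end{proof}

\section{Examples}

We first show that the pointwise condition on $R$ cannot be relaxed.

\begin{prop}
Let $n\ge2$ and $m\ne0$. There is a metric of mass $m$ which satisfies Definition 1 for every $q<n-1$, except that $R$ is only $O(|x|^{-n-1})$, and which has infinitely many smooth foliations by constant mean curvature spheres, no two of which agree outside a compact set. If $m>0$, then $R\ge0$.
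\end{prop}

\begin{proof}
For large $j$ let $I_j=[2^j,2^j(1+j^{-2})]$. Choose a smooth function $0\le\psi\le1$ which equals $1$ on each $I_j$, vanishes outside the concentric intervals of twice the length, and satisfies $|\psi'(r)|\le Cr^{-1}\log^2r$. Then $\psi(r)/r$ is integrable. For large $r$ put
\[
\mu(r)=m\exp\Big(-(n+1)\int_r^\infty\frac{\psi(s)}s\,ds\Big),\qquad g=\frac{dr^2}{1-2\mu(r)r^{1-n}}+r^2g_{S^n}.
\]
This metric has the stated decay and mass. Its scalar curvature is $R=2n\mu'r^{-n}=2n(n+1)\mu\psi r^{-n-1}$, which is integrable.

The spheres $r=\text{const}$ form a constant mean curvature foliation. On $I_j$ the function $\mu$ is a constant multiple of $r^{n+1}$. So the shell $r\in I_j$ is isometric to the region between two concentric geodesic spheres in a space form. Move the centers of the intermediate spheres along a smooth curve, parametrized by their radius, which has speed less than one and stays at the original center near both ends. This gives another smooth constant mean curvature foliation, and it can be done independently in each shell.
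\end{proof}

Next we show that the constant in 3) is optimal, even for the ends considered in \cite{Y1}. As in \cite{M2}, we use hypersurfaces of revolution. Let $g_m=(1+\frac m2|x|^{1-n})^{4/(n-1)}\delta_{ij}$ be the Schwarzschild metric.

\begin{prop}
Let $n\ge2$ and $m\ne0$. There is a metric $g=g_m+O(|x|^{2-2n})$, with corresponding decay of four derivatives, which contains embedded constant mean curvature spheres $\Sigma_j$ enclosing arbitrarily large balls, such that $H^n|\Sigma_j|_g\to2n^n|S^n|$. For large $j$ they are not leaves of $\cf_o$.
\end{prop}

\begin{proof}
We start with $g_m$ and a large $\lambda$. Let $\Sigma^-$ be the centered round sphere of radius close to $\lambda$ with $H=n/\lambda$. Fix a unit vector $e$ and a nonzero smooth function $\chi\ge0$ on $S^n$, symmetric about the axis $\R e$ and supported in $\{\la\theta,e\ra>1/2\}$.

For $a=s\lambda e$ with $3/2\le s\le5/2$, solve $\lambda H-n=\beta\chi$ in place of \eqref{LS}, with $\varphi\in\mathcal X$ axially symmetric and $\beta\in\R$. The implicit function theorem applies because $\int\chi\la\theta,e\ra>0$. It gives a strictly convex sphere $\Sigma^+$, depending continuously on $s$, with $\beta=O(\lambda^{1-n})$ and $\varphi=O(\lambda^{1-n})$ in every $C^k$. The domain $D(\Sigma^+)$ lies in the end, and $\mathcal R=O(\lambda^{-2n})$ there. So the right side of \eqref{F} is $O(\lambda^{2-n})$, and in fact $\beta=O(\lambda^{2-2n})$. Choose $s$ so that $\Sigma^+$ and $\Sigma^-$ touch externally at a point $x_o$ of the axis. Both have $H=n/\lambda$ near $x_o$.

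Keeping $\lambda$ fixed, we join them by a neck. Let $r$ be the distance from the axis, $t$ the height above $x_o$, and $v=\la\nu,\partial_r\ra$. Since $g_m$ is conformally flat, the equation $H=n/\lambda$ reads $\bar H=F(x,\nu)$, with $F$ smooth and positive near $x_o$. On a hypersurface of revolution, $(r^{n-1}v)'=r^{n-1}\bar H$. Consider the solution whose profile curve passes through $(r,t)=(\varepsilon,0)$ with $v=1$. For small $\varepsilon$ the function $r$ has a strict minimum there, and the two branches satisfy
\begin{equation}\label{ode}
v(r)=\Big(\frac\varepsilon r\Big)^{n-1}+r^{1-n}\int_\varepsilon^r\sigma^{n-1}F\,d\sigma,\qquad t(r)=\pm\int_\varepsilon^r\frac{v}{\sqrt{1-v^2}}\,d\sigma .
\end{equation}
Hence they exist on $(\varepsilon,r_o]$, with $r_o$ small and independent of $\varepsilon$, and
\[
0<v\le\frac\varepsilon r+C(r-\varepsilon)\le1-\frac{r-\varepsilon}{2r},\qquad0<\pm t\le C\Big(\varepsilon\log\frac{2r}\varepsilon+r^2\Big).
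\]
As $\varepsilon\to0$ they subconverge to solutions of \eqref{ode} with $\varepsilon=0$. These are unique by Gronwall's inequality, so they are the profiles of $\Sigma^\pm$. The convergence is smooth on $[r_o/2,r_o]$.

Interpolating on this interval, we obtain an embedded sphere $\Sigma$ which encloses $B_{\lambda/2}$. On it, $\lambda H-n$ is the sum of $\beta\chi$, supported on the far side of $\Sigma^+$, and a term supported in the interpolation region which tends smoothly to zero with $\varepsilon$. The interpolation region has a tubular neighborhood of width independent of $\varepsilon$. So for small $\varepsilon$ there is a function $u$, supported in $\{\lambda/2<|x|<4\lambda\}$, such that
\[
u=0\quad\text{and}\quad n\,\partial_Nu=\frac n\lambda-H\quad\text{on }\Sigma,\qquad\lambda^k|\partial^ku|\le C\lambda^{2-2n}\quad(0\le k\le4),
\]
with $C$ independent of $\lambda$. In the metric $e^{2u}g_m$ the sphere $\Sigma$ has constant mean curvature $n/\lambda$ and area $(2+o(1))|S^n|\lambda^n$. Carry this out for $\lambda=10^j$ and all large $j$. The supports of the functions $u$ are disjoint, and the resulting metric has the required properties.
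\end{proof}

\end{document}
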